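# Learning Quantum Entropies with Time-Varying Eigenvalue Models

Claude

*Autonomous unpublished manuscript*

**Abstract.** Many tasks in quantum information require the entropy of a state but not the state itself. In this paper we determine, up to constant factors, how many copies of a $d$-dimensional state are needed to estimate its von Neumann entropy within $\varepsilon$:
$$\min\Big\{\frac{d^2}{\varepsilon\log^2d},\ \frac{d^2}{\varepsilon^2\log^4d}\Big\}+\frac{\log^2d}{\varepsilon^2}.$$
This answers a question of Bakshi, Singh and Tan. We also determine the copy complexity of every Rényi entropy of non-integer order. The lower bounds use a construction in which the eigenbasis of a state is fixed and its eigenvalues are squares of random functions of time. The upper bounds come from band-limiting the entropy in the same square-root variable. The variance of the resulting estimator is controlled by an identity involving a complex Gaussian matrix.

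## 1. Introduction

Entropies are basic to quantum information. For example, the von Neumann entropy gives the optimal compression rate of a source, and Rényi entropies quantify entanglement in many-body systems. For a density matrix $\rho$ on $\mathbb C^d$ they are
$$S_1(\rho)=-\operatorname{tr}\rho\log\rho,\qquad S_\alpha(\rho)=\frac{\log\operatorname{tr}\rho^\alpha}{1-\alpha}\quad(\alpha\ne1).$$
We define the *copy complexity* $n_\alpha(d,\varepsilon)$ as the least $n$ for which some joint measurement of $\rho^{\otimes n}$ returns $S_\alpha(\rho)$ within $\varepsilon$, with probability at least $2/3$, for every $\rho$.

For diagonal states and $\alpha=1$ the problem is classical and solved. Polynomial approximation saves a factor $\log d$ over the plug-in estimator, and moment matching shows that this is optimal (Valiant and Valiant, 2011; Jiao et al., 2015; Wu and Yang, 2016).

An unknown eigenbasis makes the problem harder. Acharya et al. (2020) settled integer orders $\alpha\ge2$. At constant accuracy they obtained $O(d^2)$ copies for the other orders $\alpha\geq1$, and $O(d^{2/\alpha})$ for $\alpha<1$. Bavarian et al. (2016) proved $n_1=O(d^2/\varepsilon+\log^2d/\varepsilon^2)$.

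More recently, Pelecanos et al. (2026) estimated the spectrum with $o(d^2)$ copies, and Fanizza et al. (2026) showed that spectrum and entropy estimation need $d^{2-o(1)}$ copies. Bakshi et al. (2026) then found the optimal complexity of spectrum estimation and raised the corresponding question for the von Neumann entropy. Their theorem does not settle it, because passing from total variation to entropy costs a factor $\log d$ in accuracy. We know two further works of 2026 only at second hand. One is the entropy paper they cite as [GW26], which we recall as giving a subquadratic estimator. The other is a set of lower bounds by Q. Wang, which may overlap with ours. Our claim of novelty therefore rests on the upper bounds and on the exact orders that follow.

Our lower-bound model resembles the time-dependent kernel $\sum_\ell\lambda_\ell^2(t)\,\phi_\ell\otimes\phi_\ell$ of Lan (2022). There the Mercer basis is fixed, the amplitudes $\lambda_\ell(t)$ are independent random functions, and a separate component enters additively. A density matrix has the same form. We let the amplitudes jump one at a time, and we choose the additive component so that it conceals each jump.

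Several other ingredients have precedents:

- Poissonization and moment-matched priors are used as in Lepski et al. (1999) and Wu and Yang (2016). Kong and Valiant (2017) apply the method of moments to covariance spectra.
- Unbiased cycle statistics appear in O'Donnell and Wright (2015) and Bădescu et al. (2019).
- Concealing a jump is a quantum version of the undetectability of a subcritical spike (Onatski et al., 2013).
- Our variance identity is a form of Wick calculus. We estimate it through traces of powers of a non-Hermitian matrix, in the spirit of Bordenave et al. (2022).

This work makes three contributions:

1. It determines $n_1(d,\varepsilon)$ up to constants, jointly in $d$ and $\varepsilon$.
2. It does the same for every non-integer $\alpha>0$. For $\alpha<1$ and constant accuracy, the answer is $d^{1+1/\alpha}/\log^{2+2\alpha}d$.
3. It bounds the variance of analytic spectral estimators directly, without first separating large eigenvalues from small ones.

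Section 2 constructs the time-varying model. Section 3 states the theoretical results, and Section 4 describes the estimator. Section 5 concludes. The longer proofs are in Appendix A.

## 2. Generalizing Spiked State Models

Throughout, $\alpha$ is either $1$ or a positive non-integer, and $L=\log d$. Constants $c$ and $C$, and those implied by $\lesssim$ and $\asymp$, depend only on $\alpha$.

### 2.1 Poissonized Copy Model

**Definition 1 (Poisson state).** For $A\succeq0$, let
$$\Gamma(A)=e^{-\operatorname{tr}A}\bigoplus_{n\ge0}\frac{A^{\otimes n}}{n!}.$$
This state consists of a Poisson number, with mean $\operatorname{tr}A$, of copies of $A/\operatorname{tr}A$.

**Proposition 1.** There is a channel, not depending on $A$ or $A'$, that maps $\Gamma(A)\otimes\Gamma(A')$ to $\Gamma(A\oplus A')$.

*Proof.* Measure the two numbers of copies and interleave the copies uniformly at random. Expanding $(A\oplus A')^{\otimes n}$ verifies the claim. ∎

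We view each entropy as a superposition of waves in the amplitude $\sqrt x$. For non-integer $\alpha$, let $T_\alpha$ be the Taylor polynomial of the cosine of degree $2\lfloor\alpha\rfloor$. The substitution $u=s\sqrt x$ gives, for $x\ge0$,
$$x^\alpha=c_\alpha\int_0^\infty\frac{\cos(s\sqrt x)-T_\alpha(s\sqrt x)}{s^{1+2\alpha}}\,ds,\qquad x\log x=c'x+c_1\int_0^\infty\frac{\cos(s\sqrt x)-1+\frac12s^2x\,1_{s\le1}}{s^3}\,ds.\tag{1}$$
Here $c_1=4$, and $c_\alpha$ is finite and nonzero because $\cos-T_\alpha$ has constant sign.

### 2.2 Construction of the Time-Dependent Operator

#### 2.2.1 Deterministic Construction

Given an orthonormal basis $\{\phi_\ell\}$ of $\mathbb C^d$, define for $t\in[0,1]$
$$A_t=\underbrace{\sum_{\ell=1}^m\lambda_\ell^2(t)\,\phi_\ell\phi_\ell^*}_{\text{dynamic}}+\underbrace{x_0\sum_{\ell=m+1}^{m+m_0}\phi_\ell\phi_\ell^*}_{\text{background}}+\underbrace{\sum_{\ell>m+m_0}a_\ell\,\phi_\ell\phi_\ell^*}_{\text{filler}},\tag{2}$$
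where $\lambda_\ell^2(t)\le M$ and the $a_\ell\ge0$ are constants. The case $m=1$ without filler is the usual spiked model. The following condition keeps each dynamic eigenvalue hidden in the background.

**Assumption 1.** $0<x_0\le M$ and $4M^2\le x_0m_0$.

#### 2.2.2 Random Construction

Draw the basis once, from Haar measure. Fix a real even Schwartz function $w\ne0$ such that $\hat w(s)=\int w(\xi)\cos(s\xi)\,d\xi$ is nonnegative and supported in $3\le|s|\le4$. All moments of $w$ vanish, so we can scale it to make its positive and negative parts $w_\pm$ probability densities.

Draw $\xi_\ell^0\sim w_-$ and $\xi_\ell^1\sim w_+$, all independently. For an integer $K$, set
$$\lambda_\ell(t)=\sqrt M\,\sin\big(\xi_\ell(t)/K\big),\qquad \xi_\ell(t)=\begin{cases}\xi^0_\ell,&t<\ell/m,\\ \xi_\ell^1,&t\ge \ell/m.\end{cases}\tag{3}$$
Write $y_0=\lambda_1^2(0)$, $y_1=\lambda_1^2(1)$ and $b=M/K^2$. Let $\varphi(x)=x^\alpha$ for $\alpha\ne1$, and $\varphi(x)=x\log x$ for $\alpha=1$.

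**Proposition 2.** The variables $y_0$ and $y_1$ have the same first $K$ moments. Every fixed moment of $y_0/b$ and $y_1/b$ is bounded uniformly in $K$. For all large $K$,
$$|\mathbb E\varphi(y_1/b)-\mathbb E\varphi(y_0/b)|\ge c.$$

*Proof.* For $j\le K$, the function $\sin^{2j}(\xi/K)$ has frequencies in $[-2,2]$, where $\hat w$ vanishes. This gives the first claim. The second follows from $K^2\sin^2(\xi/K)\le\xi^2$. By dominated convergence and (1), as $K\to\infty$ the difference of expectations tends to
$$\int\varphi(\xi^2)w(\xi)\,d\xi=c_\alpha\int_0^\infty\hat w(s)s^{-1-2\alpha}\,ds\ne0.\qquad∎$$

### 2.3 Comparison of Two Scales

Informally, two scales govern the problem when $\alpha\ge1$ and there are about $N$ copies. Individual eigenvalues of $N\rho$ can be concealed up to size $\min(d,\sqrt N)$. Matching $K\asymp L$ moments conceals all of them at once, at the price of shrinking their effect to a scale smaller by $L^2$. The estimator of Section 4 resolves the spectrum down to this second scale.

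## 3. Theories

### 3.1 Indistinguishability

**Theorem 1 (Concealment).** Under Assumption 1, the model (2)–(3) satisfies
$$\|\mathbb E\,\Gamma(A_1)-\mathbb E\,\Gamma(A_0)\|_1\le m\,2^{1-K}.$$

*Proof.* See Appendix A.1.

### 3.2 Variance of Spectral Estimators

On $n$ copies, let $P_j$ be the sum of the cyclic permutations $(a_1\,\cdots\,a_j)$ over all ordered $j$-tuples of distinct copies. These operators are Hermitian and commute with one another. For $g(x)=\sum_{j\ge1}g_jx^j$ with real coefficients, define
$$\hat g=\sum_jg_jP_j,$$
which is a finite sum for each $n$. We also write $\hat g$ for the outcome of measuring this observable in $\Gamma(A)$.

Let $G$ be a $d\times d$ matrix of independent standard complex Gaussians. Let $Q_j(g)$ be the part of $\operatorname{tr}g(A+GA^{1/2})$ that is homogeneous of degree $j$ in $G$. We write $\|\cdot\|_2$ for the $L^2$ norm of a random variable.

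**Theorem 2 (Gaussian Representation).** Suppose that $\sum_j|g_j|R^j=O(e^{C\sqrt R})$ as $R\to\infty$. Then
$$\|\hat g-\operatorname{tr}g(A)\|_2^2\le\mathbb E\big|\operatorname{tr}g(A+GA^{1/2})-\operatorname{tr}g(A)\big|^2=\sum_{j\ge1}\|Q_j(g)\|_2^2,$$
with equality for polynomials.

*Proof.* See Appendix A.2.

The higher-order terms are controlled by the effective dimension $D(h)=\operatorname{tr}A(A+h)^{-1}$. Set $u(s)=s^2D(s^{-2})$.

**Theorem 3 (Variance of a Wave).** Suppose that $D(h)\le h$, that $0<s\le1$, and that $J\ge2$ is an integer. Then
$$\sum_{j\ge J}\big\|Q_j\big(\cos(s\sqrt\cdot\,)\big)\big\|_2\le C_J\,e^{2s\sqrt h}\,u(s)^{J/2}.$$

*Proof.* See Appendix A.3.

### 3.3 Copy Complexity

Define
$$\beta=\min(\alpha,1),\qquad \delta=\varepsilon^{\beta/\alpha}L^{2\beta},\qquad n^\circ=\frac{d^{1+1/\beta}}{\max(\delta,\delta^{1+\beta})^{1/\beta}}.$$
Let $V_1=L^2$, and let $V_\alpha=d^{|1-1/\alpha|}$ for $\alpha\ne1$.

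**Theorem 4 (Copy Complexity of Quantum Entropies).** There are $d_0$ and $\varepsilon_0>0$, depending only on $\alpha$, such that for all $d\ge d_0$ and $0<\varepsilon\le\varepsilon_0$,
$$n_\alpha(d,\varepsilon)\asymp n^\circ+\frac{V_\alpha}{\varepsilon^2}.$$

*Proof.* See Appendices A.5 and A.6.

| Order | $n^\circ$ when $\delta\ge1$ | $n^\circ$ when $\delta\le1$ | $V_\alpha$ |
|---|---|---|---|
| $0<\alpha<1$ | $d^{1+1/\alpha}/(\varepsilon^{1+1/\alpha}L^{2+2\alpha})$ | $d^{1+1/\alpha}/(\varepsilon^{1/\alpha}L^2)$ | $d^{1/\alpha-1}$ |
| $\alpha=1$ | $d^2/(\varepsilon^2L^4)$ | $d^2/(\varepsilon L^2)$ | $L^2$ |
| non-integer $\alpha>1$ | $d^2/(\varepsilon^{2/\alpha}L^4)$ | $d^2/(\varepsilon^{1/\alpha}L^2)$ | $d^{1-1/\alpha}$ |

Table 1: The terms in Theorem 4.

**Remark 1.** At constant accuracy, the von Neumann entropy needs $\Theta(d^2/\log^4d)$ copies. The saving over the quadratic bound is thus four logarithms, whereas the classical saving over the linear bound is one.

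## 4. Inference and Adaptation

### 4.1 Band-Limited Estimator

Let $A=N\rho$ and $F=\operatorname{tr}A^\alpha$. Put $f(x)=x^\alpha$ for $\alpha\ne1$, and $f(x)=x\log(x/N)$ for $\alpha=1$. Then $\operatorname{tr}f(A)$ equals $N^\alpha e^{(1-\alpha)S_\alpha}$ in the first case and $-NS_1$ in the second.

Given a scale $h$, set $k=\lceil L/4\rceil$, $\tau=k/\sqrt h$ and $B_h=d\tau^{-2\alpha}$. We remove the frequencies above $\tau$ by defining
$$g_h=f-r,\qquad r(x)=c_\alpha\int_\tau^\infty\frac{\cos(s\sqrt x)-1}{s^{1+2\alpha}}\,ds.\tag{4}$$
By (1), $g_h$ is an integral of compensated waves with frequencies $s\le\tau$, plus a polynomial of degree at most $\lfloor\alpha\rfloor$. It is therefore entire, vanishes at $0$, and satisfies the hypothesis of Theorem 2. Our estimator of $\operatorname{tr}f(A)$ is $\hat g_h$.

**Proposition 3.** Let $d$ be large, and assume one of the following:

- (a) $\alpha\ge1$, $N\ge d^2/k^4$ and $h=\min(d,\sqrt N)$;
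- (b) $\alpha<1$, $h\ge\sqrt d$ and $h\ge\min(d,F^{1/(1+\alpha)})$.

Then
$$|\operatorname{tr}g_h(A)-\operatorname{tr}f(A)|\le C_0B_h,\qquad\|\hat g_h-\operatorname{tr}g_h(A)\|_2\lesssim F\sqrt{V_\alpha/N}+d^{-1/3}B_h.$$

*Proof.* See Appendix A.4.

### 4.2 Choice of Scale

For $\alpha\ge1$ we take $h$ as in (a). For $\alpha<1$ and $\delta\le1$ we take $h=d$.

For $\alpha<1$ and $\delta>1$ the best scale depends on $F$, and we use the method of Lepski (1990). Measure the commuting observables $\hat g_h$ for all $h=2^{-i}d\ge d/L^{2\alpha}$, $i\geq 0$, and form the intervals
$$I_h=\big[\hat g_h-(C_0+2)B_h,\ \hat g_h+(C_0+2)B_h\big].$$
Intersect them in order of decreasing $h$ for as long as the intersection is nonempty. Output the midpoint of the last nonempty intersection.

## 5. Conclusion

In this paper we have determined the copy complexity of the von Neumann entropy and of all non-integer Rényi entropies. Both bounds use the square-root parametrization of a spectrum in a fixed basis. The least favorable priors oscillate just above a cutoff frequency, and the estimator keeps the frequencies below a cutoff of the same order.

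There are several directions for further work. We do not identify the leading constants, and our bounds are not uniform as $\alpha$ approaches an integer. It would also be interesting to extend Theorem 3 to functionals of two noncommuting states.

---

# SUPPLEMENTARY MATERIAL

## A. Proofs

### A.1 Proof of Theorem 1

Between times $(\ell-1)/m$ and $\ell/m$, only the $\ell$-th eigenvalue changes. It suffices to bound the trace distance across this step by $2^{1-K}$.

Condition on the other eigenvalues. Join $\phi_\ell$ to the background, obtaining a block of dimension $d'=m_0+1$. The Haar average on $\mathbb C^d$ is unchanged if we first rotate this block by an independent Haar unitary. By Proposition 1 and contraction of the trace norm under channels, it suffices to bound $\|\Delta\|_1$, where
$$\Delta=\mathbb E\,\Gamma\big(x_0I+(y_1-x_0)vv^*\big)-\mathbb E\,\Gamma\big(x_0I+(y_0-x_0)vv^*\big)$$
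and $v$ is a uniform unit vector in $\mathbb C^{d'}$.

Let $\sigma=\Gamma(x_0I)$. By the Cauchy–Schwarz inequality, $\|\Delta\|_1^2\le\operatorname{tr}\sigma^{-1}\Delta^2$. Summing over the number of copies gives
$$\operatorname{tr}\sigma^{-1}\Gamma(A)\Gamma(A')=\exp\big\{\operatorname{tr}\big[(A-x_0I)(A'-x_0I)\big]/x_0\big\}.$$
Independent uniform unit vectors satisfy $\mathbb E|\langle v,v'\rangle|^{2j}=j!/\big(d'(d'+1)\cdots(d'+j-1)\big)$. Therefore
$$\operatorname{tr}\sigma^{-1}\Delta^2=\sum_{j\ge0}\frac{\big(\mathbb E(y_1-x_0)^j-\mathbb E(y_0-x_0)^j\big)^2}{x_0^j\,d'(d'+1)\cdots(d'+j-1)}.$$
The terms with $j\le K$ vanish by Proposition 2. Assumption 1 gives $|y_i-x_0|^2\le M^2\le x_0d'/4$, so each remaining term is at most $4^{1-j}$. The sum is at most $4^{1-K}$. ∎

### A.2 Proof of Theorem 2

First let $g$ be a polynomial. Let $O_j$ be $g_j$ times the average of all $j$-cycles on $j$ copies. Then $\operatorname{tr}g(X)=\sum_j\operatorname{tr}(O_jX^{\otimes j})$ for every matrix $X$. Moreover, $\hat g$ is the sum of the $O_j$ over all injective placements among the available copies.

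For any operator $O$ on $j$ copies, the sum over its injective placements has expectation $\operatorname{tr}(OA^{\otimes j})$ in $\Gamma(A)$. This is the formula for Poisson factorial moments. In particular, $\mathbb E\hat g=\operatorname{tr}g(A)$.

Define the Hermitian, permutation-invariant operators
$$W_i=\sum_{j\ge i}\frac{j!}{(j-i)!}\operatorname{tr}_{i+1,\dots,j}\big[O_j(I^{\otimes i}\otimes A^{\otimes(j-i)})\big].$$
They satisfy $\operatorname{tr}g(A+X)=\sum_i\operatorname{tr}(W_iX^{\otimes i})/i!$.

In $\hat g^2$, placements of $O_j$ and $O_l$ can overlap in $i$ copies in $\binom ji\binom li\,i!$ patterns. Tracing out the unshared copies yields
$$\mathbb E\hat g^2=\sum_{i\ge0}\frac1{i!}\operatorname{tr}(A^{\otimes i}W_i^2).$$
The term $i=0$ is $(\operatorname{tr}g(A))^2$.

On the other hand, $Q_i(g)=\operatorname{tr}\big[(A^{1/2})^{\otimes i}W_i\,G^{\otimes i}\big]/i!$. Wick's formula has $i!$ pairings, which contribute equally by permutation invariance. Hence $\|Q_i(g)\|_2^2=\operatorname{tr}(A^{\otimes i}W_i^2)/i!$. The $Q_i$ are orthogonal because $G$ and $e^{\mathrm i\theta}G$ have the same law. This proves the equality.

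For general $g$, apply the equality to its Taylor truncations. For each fixed number of copies, the truncated observables eventually equal $\hat g$, so Fatou's lemma applies on the left. Dominated convergence applies on the right, by the growth hypothesis. The expansion into $\sum_j\|Q_j(g)\|_2^2$ is Parseval's identity in $\theta$. ∎

### A.3 Proof of Theorem 3

By unitary invariance, take $A=\operatorname{diag}(x_\ell)$ with $x_\ell=\lambda_\ell^2$ and $\lambda_\ell\ge0$. Let $T_z=A^{1/2}(z-A)^{-1}$. Expanding $\log\det(I-GT_z)$ in Cauchy's formula gives
$$Q_j(g)=\frac1{2\pi\mathrm i\,j}\oint g'(z)\operatorname{tr}(GT_z)^j\,dz=\frac1j\sum_{i_1,\dots,i_j}g'[x_{i_1},\dots,x_{i_j}]\prod_{a=1}^j\lambda_{i_a}G_{i_ai_{a+1}}.\tag{5}$$
Here the contour surrounds the spectrum, $i_{j+1}=i_1$, and the brackets denote divided differences.

**Traces of powers.** Let $\theta_\ell=x_\ell/|z-x_\ell|^2$, $p=\sum_\ell\theta_\ell$ and $\theta_*=\max_\ell\theta_\ell$. Let $\gamma$ be the cycle $(1\,\cdots\,j)$.

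In Wick's formula for $\|\operatorname{tr}(GT_z)^j\|_2^2$, the pairing $\sigma\in S_j$ forces the indices to be constant on the cycles of $\sigma^{-1}\gamma\sigma\gamma^{-1}$. A cycle of length $l$ contributes $\sum_\ell\theta_\ell^l\le p\,\theta_*^{l-1}$. Each permutation arises in this way from at most $j$ pairings. Hence, for $j\ge2$,
$$\|\operatorname{tr}(GT_z)^j\|_2^2\le j\sum_{\pi\in S_j}p^{\#\pi}\theta_*^{\,j-\#\pi}=j\prod_{i=0}^{j-1}(p+i\theta_*)\le2j\,p^2(p+j\theta_*)^{j-2},\tag{6}$$
where $\#\pi$ is the number of cycles of $\pi$.

**The contour.** Take $g(z)=\cos(s\sqrt z)$. Deform the contour to the parabola $z=\zeta^2$, where $\zeta=v-\mathrm i\eta$ and $v\in\mathbb R$. On this parabola $|g'(z)\,dz|\le se^{s\eta}\,dv$. The closing arcs contribute nothing in the limit, since the trace is $O(|z|^{-j})$.

Factoring $z-x_\ell=(\zeta-\lambda_\ell)(\zeta+\lambda_\ell)$ gives
$$\theta_\ell\le\frac{x_\ell}{x_\ell+\eta^2}\cdot\frac1{(|v|-\lambda_\ell)^2+\eta^2}.$$
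With $D=D(\eta^2)$, it follows that
$$p\le D/\eta^2,\qquad\theta_*\le\min(1,D)/\eta^2,\qquad\int p\,dv\le2\pi D/\eta.$$
By (5), (6) and Minkowski's inequality,
$$\|Q_j\|_2\le e^{s\eta}\,\frac{sD}{\eta}\,\chi^{j/2-1},\qquad\text{where }\chi=\frac{D+j\min(1,D)}{\eta^2}.$$

Now choose $\eta^2=4(h+j)+s^{-2}$. Since $D\le D(h)\le h$, we have $\chi\le1/4$. Since $\eta\ge1/s$, we also have $\chi\le(1+j)u(s)$ and $sD/\eta\le u(s)$. Finally, $s\eta\le1+2s\sqrt h+2\sqrt j$. For $j\ge J$ these bounds give
$$\|Q_j\|_2\le e^{1+2s\sqrt h}\,u(s)^{J/2}\cdot(1+j)^{J/2-1}e^{2\sqrt j}\,2^{J-j}.$$
Summing over $j$ completes the proof. ∎

### A.4 Proof of Proposition 3

The bias bound follows from $|r|\lesssim\tau^{-2\alpha}$.

In this proof write $g=g_h$, $B=B_h$, $b=\tau^{-2}$ and $J=\max(2,\lfloor\alpha\rfloor+1)$. We have $D(h)\le\min(d,N/h)$. For $\alpha<1$ we also have $D(h)\le Fh^{-\alpha}$. Thus $D(h)\le h$ in both cases (a) and (b). In both cases $h\ge\sqrt d$, so $\tau\le1$ for large $d$. By Theorem 2, it remains to bound the $Q_j(g)$.

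**Orders $j\ge J$.** These terms annihilate polynomials of degree at most $\lfloor\alpha\rfloor$. Theorem 3 therefore gives
$$\sum_{j\ge J}\|Q_j(g)\|_2\lesssim\int_0^\tau e^{2s\sqrt h}\,u(s)^{J/2}s^{-1-2\alpha}\,ds.$$

For $h^{-1/2}\le s\le\tau$, we have $D(s^{-2})\le D(h/k^2)\le k^2h$, and so $u\le k^4$. This range contributes at most $Ce^{2k}k^{2J}h^\alpha\lesssim d^{-1/3}B$, because $e^{2k}\lesssim\sqrt d$.

For $s\le h^{-1/2}$, the exponential factor is bounded and $u\le\min(ds^2,Ns^4)$. There are three cases.

- If $\alpha<1$, then $J=2$. The contribution is at most $Cdh^{\alpha-1}\lesssim d^{-1/3}B$.
- If $\alpha\ge1$ and $h=\sqrt N$, then $u^{J/2}\le(hs^2)^J$. Since $J>\alpha$, the contribution is at most $Ch^\alpha\lesssim d^{-1/3}B$.
- If $\alpha\ge1$ and $h=d$, then $N\ge d^2$. Split the range at $s_*=\sqrt{d/N}$. Below $s_*$ use $u\le Ns^4$. Above $s_*$ use $u^{J/2}\le\sqrt d\,s$, which holds because $u\le ds^2\le1$. Each part is at most $C(d/\sqrt N)(N/d)^\alpha\lesssim F/\sqrt N$, since $F\ge d(N/d)^\alpha$.

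**Order $j=1$, for $\alpha=1$.** By (5), $\|Q_1\|_2^2=\sum_\ell x_\ell\,g'(x_\ell)^2$. From (4) we get $xr'(x)^2\le4b$. Every probability vector satisfies $\sum_\ell p_\ell(1+\log p_\ell)^2\lesssim L^2$. Hence $\|Q_1\|_2^2\lesssim NL^2+B$. This suffices, because $F=N$ and $B\ge d$.

**Order $j=1$, for $\alpha<1$.** Here
$$g'(x)=-\tfrac12c_\alpha\,x^{\alpha-1}\int_0^{\tau\sqrt x}v^{-2\alpha}\sin v\,dv,$$
so $|g'(x)|\lesssim(x+b)^{\alpha-1}$. Let $x_*=(F/d)^{1/\alpha}$. Since $F\ge N^\alpha$, we have $x_*\ge Nd^{-1/\alpha}$.

The eigenvalues above $x_*$ contribute at most $CFx_*^{\alpha-1}=Cdx_*^{2\alpha-1}$ to $\|Q_1\|_2^2$. Each of the others contributes at most $C(x_*^{2\alpha-1}+b^{2\alpha-1})$. Therefore
$$\|Q_1\|_2^2\lesssim\frac{F^2}{dx_*}+\frac{B^2}{db}\le\frac{F^2V_\alpha}N+\frac{B^2}d.$$

**Orders $1\le j\le\lfloor\alpha\rfloor$, for $\alpha>1$.** Each derivative of $\cos\sqrt x$ is bounded on $[0,\infty)$. Since $j<\alpha$, (4) gives $|r^{(j)}|\lesssim b^{\alpha-j}$, and hence $|g^{(j)}(x)|\lesssim(x+b)^{\alpha-j}$.

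By Wick's formula, the second moment of a homogeneous polynomial of degree $j$ in the entries of $G$ is at most $j!$ times the sum of its squared coefficients. Apply this to the last expression in (5), and bound each divided difference using the largest of its nodes. This gives
$$\|Q_j\|_2^2\lesssim N^{j-1}\sum_\ell(x_\ell+b)^\mu,\qquad\mu=2\alpha-2j+1.$$

Condition (a) implies $b\le N/d$, so $\sum_\ell(x_\ell+b)^\alpha\lesssim F$. Comparing the $\ell^\mu$ and $\ell^\alpha$ norms, and using $F^{1/\alpha}\ge Nd^{1/\alpha-1}$, we obtain
$$\|Q_j\|_2^2/F^2\lesssim N^{-j}d^{E_j},\qquad E_j=(1-\mu/\alpha)_++(1-1/\alpha)(2j-1).$$
For $j=1$, $E_1=1-1/\alpha$. For $j\ge2$, we have $(1-\mu/\alpha)_+<(2j-2)/\alpha$, so $E_j<1-1/\alpha+2(j-1)$. Since $N\ge d^2/k^4$, the bound is $O(V_\alpha/N)$ in every case. ∎

### A.5 Proof of Theorem 4: Upper Bound

Take $N=\Lambda(n^\circ+V_\alpha/\varepsilon^2)$, where $\Lambda$ is a large constant. With $\lceil2N\rceil$ copies we can simulate $\Gamma(N\rho)$, except with probability at most $1/N$.

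It suffices to estimate $\operatorname{tr}f(A)$ within $c\varepsilon F$ with probability $0.9$, for a small constant $c$. Note that $\sqrt{V_\alpha/N}\le\varepsilon/\sqrt\Lambda$.

**Case $\alpha\ge1$.** Since $n^\circ\ge d^2/L^4$, condition (a) holds. Considering $\delta\ge1$ and $\delta<1$ separately gives
$$dh/N=\min(d^2/N,\,d/\sqrt N)\le\delta/\sqrt\Lambda.$$
Therefore $B_h/F\le(dh/Nk^2)^\alpha\lesssim\varepsilon\Lambda^{-\alpha/2}$. Proposition 3 and Chebyshev's inequality finish this case.

**Case $\alpha<1$, $\delta\le1$.** With $h=d$, we have $B_h/F\le d^{1+\alpha}k^{-2\alpha}N^{-\alpha}\lesssim\varepsilon\Lambda^{-\alpha}$. We conclude in the same way.

**Case $\alpha<1$, $\delta>1$.** Now $F\ge N^\alpha\ge\Lambda^\alpha(d/\delta)^{1+\alpha}$. Thus $h_*=\min(d,F^{1/(1+\alpha)})$ is at least $d/L^{2\alpha}$. Let $h_0$ be the smallest grid point that is at least $h_*$. Then $h_0\le2h_*$, and
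$$B_{h_0}/F\lesssim dk^{-2\alpha}F^{-1/(1+\alpha)}\lesssim\varepsilon\Lambda^{-\alpha/(1+\alpha)}.$$

For large $d$ we have $\sqrt{V_\alpha/N}\le d^{-3/4}$, and the grid has $O(\log L)$ points. By Proposition 3 and a union bound, with probability $1-o(1)$,
$$|\hat g_h-F|\le(C_0+1)B_h+d^{-1/2}F\quad\text{for all grid points }h\ge h_0.$$

If $F\le d^{1+\alpha}$, then $d^{-1/2}F\le d^{-1/2}h^{1+\alpha}\le B_h$ for these $h$. All the corresponding intervals then contain $F$, so the output lies in $I_{h_0}$. If $F>d^{1+\alpha}$, then $h_0=d$, and the output lies in $I_{h_0}$ by construction.

In both cases the error is $O(B_{h_0}+d^{-1/2}F)$. This is at most $c\varepsilon F$, because $\varepsilon>L^{-2\alpha}$. ∎

### A.6 Proof of Theorem 4: Lower Bound

**Step 1: the term $V_\alpha/\varepsilon^2$.** For $\alpha\le1$, consider the states
$$\rho_\theta=\operatorname{diag}\Big(1-\theta,\ \frac\theta{d-1},\dots,\frac\theta{d-1}\Big).$$
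For $\alpha>1$, exchange $\theta$ and $1-\theta$. Compare $\theta$ with $\theta'$, where:

- for $\alpha=1$, $\theta=1/4$ and $\theta'=\theta+3\varepsilon/\log(d-1)$;
- for $\alpha\ne1$, $\theta=1/V_\alpha$ and $\theta'=(1+C\varepsilon)\theta$.

For $\alpha=1$, the entropies differ by at least $3\varepsilon$. For $\alpha\ne1$, the eigenvalues proportional to $\theta$ carry a constant fraction of $\operatorname{tr}\rho_\theta^\alpha$. Their contribution changes by a relative amount of order $C\varepsilon$, while the rest changes by a relative amount $O(\theta C\varepsilon)$. For large $C$ and $d$, the entropies again differ by at least $3\varepsilon$.

Copies of $\rho_\theta$ can be prepared from Bernoulli$(\theta)$ variables. Pinsker's inequality therefore gives
$$n_\alpha\gtrsim\theta/(\theta'-\theta)^2\asymp V_\alpha/\varepsilon^2.$$

**Step 2: choice of model.** Let $\kappa<1$ be a small constant, and put $N=\kappa n^\circ$. By Step 1 we may assume that $N\ge V_\alpha/\varepsilon^2$. Suppose, for a contradiction, that $n_\alpha\le N/2$. Use the model (2)–(3) with
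$$m=\lfloor d/3\rfloor,\qquad K=\lceil3L\rceil,\qquad M=\min\big(m/4,\ \tfrac12N^{\beta/(1+\beta)}\big).$$
The remaining parameters depend on $\alpha$:

- For $\alpha\ge1$, take $m_0=m$ and $x_0=4M^2/m$. The filler has $m$ eigenvalues equal to $N/m$.
- For $\alpha<1$, take $m_0=\lceil4M\rceil$ and $x_0=M$. The filler has one eigenvalue equal to $N$.

All other eigenvalues are zero. Assumption 1 holds, $\operatorname{tr}A_t\ge N$, and $b=M/K^2\ge1$ for large $d$.

Let $F_0$ be the sum of the $\alpha$-th powers of the background and filler eigenvalues. Then $F_0\asymp m(N/m)^\alpha$ for $\alpha\ge1$, and $F_0\asymp N^\alpha$ for $\alpha<1$. With $\varrho=m(b/N)^\beta$, it follows that $mb^\alpha\asymp\varrho^{\alpha/\beta}F_0$.

Put $a=dN^{-\beta/(1+\beta)}$. Then
$$\varrho\asymp L^{-2\beta}\min(a,a^{1+\beta}),\qquad a^{1+\beta}=\kappa^{-\beta}\max(\delta,\delta^{1+\beta}).$$
Hence
$$\kappa^{-\alpha/(1+\beta)}\varepsilon\lesssim\varrho^{\alpha/\beta}\lesssim\kappa^{-\alpha}\varepsilon.\tag{7}$$
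After fixing $\kappa$, we choose $\varepsilon_0$ so that $\varrho\le1$.

**Step 3: a test between times $0$ and $1$.** Given $\Gamma(A_t)$, let $Z$ be the number of copies and let $T=\operatorname{tr}A_t$. With probability at least $0.96$, we have $|Z-T|\le5\sqrt T$, and then $Z\ge N/2$. Run the assumed estimator on the first $n_\alpha$ copies, obtaining $\hat S$.

Suppose first that $\alpha\ne1$. If the estimator succeeds, then $Z^\alpha e^{(1-\alpha)\hat S}$ estimates $\operatorname{tr}A_t^\alpha$ with relative error $O(\varepsilon+N^{-1/2})=O(\varepsilon)$.

By Proposition 2, the means of $\operatorname{tr}A_0^\alpha$ and $\operatorname{tr}A_1^\alpha$ are both of order $F_0$ and differ by at least $cmb^\alpha$. Their standard deviations are $O(\sqrt m\,b^\alpha)$. By (7), for small $\kappa$ the gap is a large multiple of the estimation error.

Suppose now that $\alpha=1$, and consider
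$$\Psi_t=\operatorname{tr}A_t\log(A_t/N)=T\log(T/N)-T\,S_1(A_t/T).$$
With probability $1-o(1)$ we have $T\lesssim N$. If the estimator succeeds, then $Z\log(Z/N)-Z\hat S$ estimates $\Psi_t$ within $O(N\varepsilon+\sqrt N\,L)=O(N\varepsilon)$.

The random part of $\Psi_t$ is
$$b\sum_\ell\varphi\big(\lambda_\ell^2(t)/b\big)+\log(b/N)\sum_\ell\lambda_\ell^2(t).$$
By Proposition 2, the means of $\Psi_0$ and $\Psi_1$ differ by at least $cmb=c\varrho N$. The assumption $N\ge L^2/\varepsilon^2$ and the bound $N\le d^2/(\varepsilon L^2)$ together force $N\le d^4$. The standard deviations are therefore $O(\sqrt m\,bL)=o(mb)$. Again (7) makes the gap a large multiple of the estimation error.

In either case, thresholding at the midpoint of the two means distinguishes $\mathbb E\,\Gamma(A_0)$ from $\mathbb E\,\Gamma(A_1)$. Each error probability is at most $1/3+0.04+o(1)$. However, by Theorem 1 the two error probabilities sum to at least $1-m2^{-K}=1-o(1)$. This contradiction shows that $n_\alpha>\kappa n^\circ/2$. ∎
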